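\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\loc}{\mathrm{loc}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\osc}{\operatornamewithlimits{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Large drift below $L_d$]
{Harnack inequality for elliptic equations with large drift below $L_{d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
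We consider uniformly elliptic equations in nondivergence form with
measurable main coefficients and drift $b$. We prove that, for some $q<d$,
the Harnack constant is at most $\exp(N+N\|b\|_{L_q})$ for all solutions
obeying the weak maximum principle. No smallness and no condition on
$\operatorname{div}b$ is imposed. H\"older estimates for Morrey drift of
any size follow. If $d\geq3$ and the main coefficients are almost in VMO,
any $q>d-1$ can be taken. In the plane, with ellipticity ratio $K$, any
$q>2K/(K+1)$ can be taken for bounded $b$. Both thresholds are sharp.
As an application, for VMO coefficients and an arbitrary drift in weak
$L_d$, the Dirichlet problem has a solution to which all natural
approximations converge.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the uniformly elliptic equation
\begin{equation}\label{eq}
a^{ij}(x)D_{ij}u+b^{i}(x)D_{i}u=0
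\end{equation}
with measurable coefficients in a domain of $\bR^d$, $d\geq2$. We write it
as the inequality
\begin{equation}\label{ineq}
|a^{ij}D_{ij}u|\leq \gb(x)|Du| .
\end{equation}
In this form it also covers fully nonlinear uniformly elliptic equations
$H(u,Du,D^2u,x)=0$ with $|H(u,Du,0,x)|\leq\gb(x)|Du|$, convex or not.
We ask how singular and how large $\gb$ can be if the Harnack inequality
and the H\"older estimate are to survive.

For bounded $\gb$ these estimates are due to Krylov and Safonov \cite{KS}.
Safonov \cite{Sa10} proved them for $\gb\in L_d$, with constants depending
only on the norm; see also Mooney \cite{Mo}. Krylov \cite{Kr21,Kr26} and
Dong and Krylov \cite{DKr} went beyond $L_d$ by using the Morrey condition
\begin{equation}\label{morrey}
r\Big(\frac1{|B|}\int_{B}\gb^{q}\,dx\Big)^{1/q}\leq\hat b
\quad\text{for all balls $B$ of radius $r\leq R_0$},
\end{equation}
with some $q<d$. Their theory includes the Aleksandrov estimate, the Harnack
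inequality and solvability, provided that $\hat b$ is small. The following
standard example explains why $L_d$, or else smallness, has been regarded
as necessary.

\begin{example}\label{ex0}
The function $u=|x|^2$ solves $\Delta u+b^iD_iu=0$ with $b=-d\,x/|x|^2$.
This $b$ satisfies \eqref{morrey} for all $q<d$, and $u$ violates the
Harnack inequality. Next, let $b_n=bI_{|x|>1/n}$ and let $v_n$ solve
$\Delta v_n+b_n^iD_iv_n=-1$ in the unit ball with zero boundary values.
Then $-v_n'(r)\geq r\log(nr)$ for $r>1/n$, so $v_n(0)\to\infty$. Thus there
is no Aleksandrov estimate in terms of $\hat b$, even for bounded drifts.
\end{example}

The function $|x|^2$ also violates the weak minimum principle, which a
solution with bounded drift never does. We show that this is the only
obstruction. There is $q=q(d,\delta)<d$, where $\delta$ is the ellipticity
constant, such that
\begin{equation}\label{intro}
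\sup_{B_{1/2}}u\leq \exp\big(N+N\|\gb\|_{L_q(B_1)}\big)\inf_{B_{1/2}}u
\end{equation}
for all nonnegative solutions which obey the weak maximum and minimum
principles. In particular, \eqref{intro} holds for all nonnegative solutions
if $\gb$ is bounded or is in $L_d$. The norm in \eqref{intro} is
supercritical, and nothing is assumed at small scales. The H\"older estimate
under \eqref{morrey} with {\em arbitrary} $\hat b$ is an immediate
consequence.

For the Laplacian, and for main coefficients almost in VMO when $d\geq3$,
the threshold for $q$ is $d-1$. In the plane we find the threshold for
measurable coefficients. We do not decide what happens at the thresholds,
and we do not find the best $q$ for measurable coefficients when $d\geq3$.
We also solve the Dirichlet problem for \eqref{eq} with VMO coefficients and
any drift in weak $L_d$, for instance $cx/|x|^2$ with any $c$.

The earlier Harnack inequalities for large drifts outside $L_d$ that are
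known to us concern divergence form equations and need a condition on
$\operatorname{div}b$; see Nazarov and Ural'tseva \cite{NU} and Albritton
and Dong \cite{AD}. Likewise, the results of R\"ockner and Zhao \cite{RZ}
on drift in weak $L_d$ assume either smallness or a condition on
$\operatorname{div}b$. The first power of the norm in \eqref{intro} is
optimal. For comparison, the bound of Sirakov and Souplet \cite{SS} for
$q>d$ contains the power $q/(q-d)$.

The usual proofs start from the Aleksandrov estimate, which is false here.
Our substitute is a comparison theorem (Theorem \ref{thm-comp}). To prove it
we add to a barrier a small multiple of the potential
$\int|x-y|^{\alpha}\gb^q(y)\,dy$, with $\alpha<1$. When $d-q$ is small, this
potential has a well around every point at which the Morrey density of $\gb$
is large. By the minimum principle the barrier cannot touch a solution from
inside a well. At all other points the drift satisfies \eqref{morrey} with
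small $\hat b$, and there it is removed by a corrector taken from
\cite{Kr21}.

Several ingredients have a history. Potentials with power kernels were used
as barriers by Landis \cite{La}. Combining the maximum principle with an
embedding theorem on a well chosen sphere is an old device; see
\cite{Ma,BS,AD}. The planar case rests on the representation of Bers and
Nirenberg \cite{BN} and on a theorem of Astala, Iwaniec and Saksman
\cite{AIS}. Lemma \ref{lem-ball} adapts an argument of Cerutti, Escauriaza
and Fabes \cite{CEF} and Safonov \cite{Sa94}.

Section \ref{sec-main} contains the statements and the examples showing
their sharpness. In Section \ref{sec-aux} we collect the tools. The
comparison theorem and the Harnack inequality are proved in Section
\ref{sec-int}, and the Dirichlet problem is treated in Section \ref{sec-dir}.

Our notation is as follows. $B_r(x)$ is the open ball of radius $r$ centered
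at $x$, and $B_r=B_r(0)$. For a ball $B$ of radius $r$ put
$$
\|f\|_{p,B}=\Big(\frac1{|B|}\int_B|f|^p\,dx\Big)^{1/p},\qquad
\beta_q(B)=r\|\gb\|_{q,B}.
$$
The number $\beta_q(B)$ increases with $q$ and is unchanged when
\eqref{ineq} is dilated. The mean of $f$ over $B$ is $f_B$. By $\bS_\delta$
we denote the set of symmetric matrices with eigenvalues in
$[\delta,\delta^{-1}]$, and
$$
\cP^+[u]=\sup_{a\in\bS_\delta}a^{ij}D_{ij}u,\qquad
\cP^-[u]=\inf_{a\in\bS_\delta}a^{ij}D_{ij}u .
$$
Finally, $\|b\|_{L_{d,\infty}}=\sup_{t>0}t\,|\{|b|>t\}|^{1/d}$. The letter
$N$ stands for constants which may change from line to line.

\section{Main results}\label{sec-main}

Throughout, $\delta\in(0,1]$, $a$ is a Borel $\bS_\delta$-valued function on
$\bR^d$, $L=a^{ij}D_{ij}$, and $\gb\geq0$ is a finite Borel function.

\begin{definition}
A continuous function $u$ in a domain $\Omega$ obeys the {\em minimum
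principle} if $\min_{\bar D}u=\min_{\partial D}u$ for every bounded open $D$
with $\bar D\subset\Omega$. We call $u\in W^2_{d,\loc}(\Omega)$ an
{\em admissible solution} if \eqref{ineq} holds a.e.\ and both $u$ and $-u$
obey the minimum principle.
\end{definition}

If $\gb\in L_{d,\loc}$, then every $W^2_{d,\loc}$-solution of \eqref{ineq}
is admissible by Aleksandrov's theorem \cite[Theorem 9.1]{GT}. If $u$ is
admissible, so is $c_1u+c_2$ for any constants $c_1,c_2$.

The next assumption is in force only where it is mentioned. We write
$a\in VMO$ if for each $\theta>0$ it holds with some $R_0>0$.

\begin{assumption}\label{bmo}
We have $\|a-a_B\|_{1,B}\leq\theta$ for all balls $B$ of radius at most
$R_0$.
\end{assumption}

\begin{theorem}\label{thm-harnack}
There is $d_1=d_1(d,\delta)\in(d-1,d)$ with the following property. Suppose
that one of these conditions holds:

{\rm(a)} $q=d_1$;

{\rm(b)} $d\geq3$, $d-1<q\leq d$, $R\leq R_0$, and Assumption \ref{bmo}
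holds with a sufficiently small $\theta=\theta(d,\delta,q)>0$;

{\rm(c)} $d=2$, $2/(1+\delta^2)<q\leq2$, and $\gb$ is bounded.

\noindent
Then every nonnegative admissible solution in $B_R$ satisfies
\begin{equation}\label{harnack}
\sup_{B_{R/2}}u\leq\exp\big(N+N\beta_q(B_R)\big)\inf_{B_{R/2}}u
\end{equation}
whenever $\beta_q(B_R)<\infty$, where $N$ depends only on $d,\delta,q$.
\end{theorem}

By H\"older's inequality, \eqref{harnack} holds for all larger $q$ as well.
The solution $u=\exp(Ax^1)$ of $\Delta u=A|Du|$ shows that the growth of the
constant cannot be improved.

\begin{corollary}\label{cor}
Let one of {\rm(a)--(c)} hold and let $\beta_q(B_r)\leq\hat b$ for all
$r\leq R$, where $\hat b$ is any finite number. Put
$\sigma=\exp(-N-N\hat b)$. Then every admissible solution in $B_R$
satisfies, for $r\leq R$,
\begin{equation}\label{holder}
\osc_{B_{r/2}}u\leq(1-\sigma)\osc_{B_r}u,\qquad
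\osc_{B_r}u\leq2(r/R)^{\sigma}\osc_{B_R}u .
\end{equation}
\end{corollary}

The first inequality is \eqref{harnack} applied to $u-\inf_{B_r}u$, and the
second follows by iteration. In the same way, an admissible solution in
$\bR^d$ which is bounded below is constant if
$\liminf_{R\to\infty}\beta_{d_1}(B_R)<\infty$.

Case (a) rests on the following replacement for the Aleksandrov estimate.

\begin{theorem}\label{thm-comp}
Let $u,\phi\in W^2_d(B_1)$. Suppose that $u$ obeys the minimum principle and
\begin{equation}\label{hyp}
\begin{gathered}
Lu\leq\gb|Du|,\quad |D\phi|\leq1\quad\text{a.e.\ in }B_1,\\
L\phi\geq0\quad\text{a.e.\ in }\{\phi>u\},\qquad
\phi\leq u\quad\text{on }\partial B_1 .
\end{gathered}
\end{equation}
Then $\phi\leq u+N(d,\delta)\|\gb\|_{L_{d_1}(B_1)}$ in $B_1$.
\end{theorem}

Now let $\Omega$ be a bounded $C^2$ domain, $a\in VMO$, and
$g\in C(\partial\Omega)$. For bounded $b$, equation \eqref{eq} has a unique
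solution $u[b]\in W^2_{d,\loc}(\Omega)\cap C(\bar\Omega)$ equal to $g$ on
$\partial\Omega$, and $u[b]\in W^2_d(\Omega)$ if $g$ is smooth (see
\cite{CFL} and \cite[Chapter 11]{Kr08}).

\begin{theorem}\label{thm-dir}
For any $b\in L_{d,\infty}(\Omega)$ there is a unique $u\in C(\bar\Omega)$
such that $u[b_n]\to u$ uniformly in $\Omega$ whenever $b_n$ are bounded
functions, $b_n\to b$ in measure, and
$\sup_n\|b_n\|_{L_{d,\infty}}<\infty$. This $u$ equals $g$ on
$\partial\Omega$, belongs to $W^2_{p,\loc}(\Omega)$ for some $p>d/2$, and
satisfies \eqref{eq} a.e. It satisfies \eqref{harnack}, with $\gb=|b|$ and
$q=d_1$, in every ball in which it is nonnegative.
\end{theorem}

\begin{remark}
Uniqueness cannot be expressed through a Sobolev class. For the drift of
Example \ref{ex0} and $g=0$, both $0$ and $1-|x|^2$ are smooth solutions in
$B_1$, and the theorem selects the first. The same example shows that a free
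term cannot be allowed in Theorem \ref{thm-dir}.
\end{remark}

\begin{example}
The threshold $d-1$ is sharp. Let $d\geq3$, $x'=(x^2,\dots,x^d)$,
$\gamma,\eta\in(0,1]$, and
$$
u=(|x'|^2+\eta^2)^{\gamma/2}+\eta(x^1+1),\qquad \gb=|\Delta u|/|Du| .
$$
Since $D_1u=\eta$, the function $\gb$ is bounded, so $u$ is a positive
admissible solution in $B_1$ with $L=\Delta$. With $s=|x'|^2+\eta^2$ we have
$|\Delta u|\leq(d-1)\gamma s^{\gamma/2-1}$ and
$|Du|\geq\gamma|x'|s^{\gamma/2-1}$. Hence $\gb\leq(d-1)/|x'|$, and for
$q<d-1$ we get $\beta_q(B)\leq N(d,q)$ for all balls. As $\eta\downarrow0$,
$u\to|x'|^\gamma$, and $\gamma$ is arbitrary. So neither the Harnack
constant nor the modulus of continuity is controlled by $\hat b$ when
$q<d-1$.
\end{example}

\begin{example}
Let $\alpha:=1-(d-1)\delta^2>0$ and $1\leq q<d/(2-\alpha)$. We show that
there is no Harnack inequality even for arbitrarily small $\|\gb\|_{L_q}$.
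Thus the threshold in (c) is sharp, and in any dimension $d_1\to d$ as
$\delta\to0$. The building block is Pucci's radial function, familiar from
the problem of the best exponent in the Aleksandrov estimate
(see \cite{AIM06,CTW}).

Let $S\in C^{1,1}(\bR)$ be periodic with piecewise constant $S''=\pm1$. Let
$\zeta$ be smooth, $\zeta(t)=0$ for $t\leq0$, and $\zeta(t)=1$ for $t\geq1$.
For small $\eta,\ell>0$ put
$$
u_0=\eta(x^1+2)+\tfrac12(x^1_+)^2,\qquad
u_1=u_0+\ell^2\zeta(x^1/\ell)\sum_{j\geq2}S(x^j/\ell).
$$
The matrix $D^2u_1$ is bounded independently of $\ell$. It vanishes for
$x^1<0$ and equals $\operatorname{diag}(1,\pm1,\dots,\pm1)$ for $x^1>\ell$.
If a minus sign is present, this matrix is orthogonal to an element of
$\bS_\delta$, because $d-1<\delta^{-2}$.

In the part of $B_1\cap\{x^1>\ell\}$ where all signs are plus, choose
finitely many disjoint balls of radii at most $\ell$ which cover it up to a
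set of measure $\ell$. For $\rho\in(0,1)$ define $h$ by
$h'(t)=t\max(t,\rho)^{\alpha-2}$, $h(1)=1/2$. In each chosen ball $B_r(z)$
add $r^2h(|x-z|/r)-|x-z|^2/2$ to $u_1$. This gives $u\in C^{1,1}$. For
$\rho r<|x-z|<r$ the eigenvalues of $D^2u$ are proportional to
$(\alpha-1,1,\dots,1)$, and $(\alpha-1)\delta^{-1}+(d-1)\delta=0$. For
$|x-z|<\rho r$ they equal $\rho^{\alpha-2}$. Hence for a suitable $a$
$$
\|Lu\|^q_{L_q(B_1)}\leq N\big(\ell+\rho^{d-(2-\alpha)q}\big),\qquad
\|u-u_0\|_{C^1(B_1)}\leq N(\rho)\ell .
$$
Choose $\rho$ and then $\ell$ so that $\|Lu\|_{L_q}\leq\eta^2$ and
$\|u-u_0\|_{C^1}\leq\eta/2$. Then $u>0$ and $D_1u\geq\eta/2$, so
\eqref{ineq} holds with the bounded function $\gb=2|Lu|/\eta$. We have
$\|\gb\|_{L_q}\leq2\eta$, $u(0)\leq3\eta$, and $\sup_{B_{1/2}}u\geq1/8$.
\end{example}

\section{Auxiliary results}\label{sec-aux}

For $K$ vanishing outside $B_1$ set
$\|K\|_{E_{p,\mu}}=\sup_{r\leq1,\,x}r^\mu\|K\|_{p,B_r(x)}$.
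We need three facts about small Morrey drift from \cite{Kr21}.

\begin{theorem}\label{thm-kr}
There is $d_0=d_0(d,\delta)\in(d/2,d)$ for which the following holds. Let
$p>d_0$, $\mu>1$, and $p\mu\leq q<d$. There are $\hat b,\theta>0$, depending
only on $d,\delta,p,\mu$, such that, if \eqref{morrey} holds with this
$\hat b$ and some $R_0\leq1$, then:

{\rm(i)} If $D$ is bounded and open, $v\in W^2_{d_0,\loc}(D)\cap C(\bar D)$,
and $Lv\leq\gb|Dv|+f$, then
$v\geq\min_{\partial D}v-N\|f\|_{L_{d_0}(D)}$, where $N$ depends only on
$d,\delta,R_0$, and the diameter of $D$.

{\rm(ii)} If $R_0=1$, $K\geq0$ vanishes outside $B_1$, and
$\|K\|_{E_{p,\mu}}<\infty$, then there is $w\in W^2_{p,\loc}(B_2)$ such that
$\cP^+[w]+\gb|Dw|+K=0$ and, with $N=N(d,\delta,p,\mu)$,
$$
\sup_{B_2}|w|\leq N\|K\|_{L_p},\qquad
[w]_{C^{2-\mu}(\bar B_1)}\leq N\|K\|_{E_{p,\mu}} .
$$

{\rm(iii)} If Assumption \ref{bmo} holds and $v\in W^2_{d,\loc}(\Omega)$
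satisfies \eqref{ineq}, then $\|v\|_{W^2_p(D)}\leq N\sup_\Omega|v|$ for
$D\Subset\Omega$, where $N=N(d,\delta,p,\mu,R_0,D,\Omega)$.
\end{theorem}

Part (i) is Theorem 3.2 of \cite{Kr21}, and (iii) is contained in its
Theorem 2.2. Part (ii) consists of its Theorems 2.4 and 2.2 for the convex
operator $\cP^+$, together with the Morrey--Campanato embedding. Note that
$1<\mu<d/p<2$.

\begin{lemma}\label{lem-cz}
Let $1<p\leq d$. There is $\theta(d,\delta,p)>0$ such that, if Assumption
\ref{bmo} holds with $R_0=1$ and $f\in L_d(B_1)$, then the problem $Lh=-f$
in $B_1$, $h=0$ on $\partial B_1$, has a solution $h\in W^2_d(B_1)$, and
$\|h\|_{W^2_p(B_1)}\leq N(d,\delta,p)\|f\|_{L_p(B_1)}$.
\end{lemma}

\begin{proof}
Given $s\in(1,\infty)$, for small $\theta$ and large $\lambda$ the Dirichlet
resolvent $G=(\lambda-L)^{-1}$ is bounded from $L_s$ to $W^2_s$; see
\cite{DKi}. For $p=d$ the lemma follows from this, the Aleksandrov estimate
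and the method of continuity. For $p<d$, the Sobolev embedding with finitely
many exponents $s$ gives $\|G^nf\|_{L_d}\leq N\|f\|_{L_p}$ for some
$n=n(d,p)$. It remains to write $h=\sum_{k=1}^n\lambda^{k-1}G^kf+h'$, where
$Lh'=-\lambda^nG^nf$.
\end{proof}

\begin{lemma}\label{lem-phi}
There is $c_0=c_0(d,\delta)>0$ such that for any Borel
$\Gamma\subset B_{1/2}$ with $|\Gamma|\geq|B_{1/2}|/2$ there is
$\phi\in W^2_d(B_1)$ with $\phi=0$ on $\partial B_1$, $|D\phi|\leq1/2$,
$\phi\geq c_0$ in $B_{1/2}$, and $\cP^-[\phi]=0$ a.e.\ outside $\Gamma$.
\end{lemma}

\begin{proof}
By \cite{Wi}, the equation $\cP^-[\psi]=-I_\Gamma$ with zero boundary values
has a solution with $\|\psi\|_{W^2_{d+1}(B_1)}\leq N$, so that
$|D\psi|\leq N$. By the lower estimate for potentials of sets in the
Krylov--Safonov theory (see \cite{Ev}), $\psi\geq c(d,\delta)>0$ in
$B_{1/2}$. Take $\phi=\psi/(2N)$.
\end{proof}

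We fix $N_0=N_0(d,\delta)\geq1$ such that every continuous $u\geq0$ with
$\cP^-[u]\leq0\leq\cP^+[u]$ in $B_{3/4}$ in the viscosity sense satisfies
\begin{equation}\label{ks}
\sup_{B_{2/3}}u\leq N_0\inf_{B_{2/3}}u ;
\end{equation}
see \cite[Theorem 4.3]{CC}.

The next lemma is the weak type inequality for the one-dimensional maximal
function, applied to the image of $F\,dx$ under $x\mapsto|x|$.

\begin{lemma}\label{lem-radius}
Let $0\leq F\in L_1(\bR^d)$. There is $t\in(7/8,1)$ such that, for all $r>0$
and with an absolute constant $N$,
$$
\int_{||x|-t|<r}F\,dx\leq Nr\|F\|_{L_1}.
$$
\end{lemma}

The last lemma of this section produces the wells.

\begin{lemma}\label{lem-well}
Let $1/2\leq\alpha<1$ and $0<\kappa\leq(1-\alpha)/20$. Let $\nu$ be a finite
measure with compact support and $V(x)=\int|x-y|^\alpha\,\nu(dy)$. Suppose
that $\nu(B_\rho(x_0))\leq m\rho^\kappa$ for all $\rho>0$, with equality for
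$\rho=r$. Then
$$
V(x)\geq V(x_0)+\tfrac14mr^{\alpha+\kappa}\qquad\text{if }|x-x_0|=3r .
$$
\end{lemma}

\begin{proof}
We may take $x_0=0$ and $r=m=1$. Let $|x|=3$. If $|y|<1$, then
$|x-y|^\alpha-|y|^\alpha\geq2^\alpha-1\geq\sqrt2-1$. If $|y|\geq1$, then
$$
|x-y|^\alpha\geq|y|^\alpha(1-3/|y|)_+^\alpha\geq|y|^\alpha-3|y|^{\alpha-1}.
$$
Since $\nu(B_\rho\setminus B_1)\leq\rho^\kappa-1$ for $\rho\geq1$,
$$
\int_{|y|\geq1}|y|^{\alpha-1}\,\nu(dy)
\leq(1-\alpha)\int_1^\infty\rho^{\alpha-2}(\rho^\kappa-1)\,d\rho
=\frac{\kappa}{1-\alpha-\kappa}\leq\frac1{19}.
$$
Hence $V(x)-V(0)\geq\sqrt2-1-3/19>1/4$.
\end{proof}

\section{Interior estimates}\label{sec-int}

If $u\in C(\bar B_1)$ obeys the minimum principle in $B_1$, then by
continuity it obeys it on the sets $B_r(x)\cap B_1$ as well. We use this
below without comment.

\begin{proof}[\bf Proof of Theorem \ref{thm-comp}]
Fix $p\in(d_0,d)$, then $\alpha\in[1/2,1)$, and then $\kappa>0$, all
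depending only on $d,\delta$, so that
$$
1-\alpha\leq(d-1)\delta^2,\qquad \kappa\leq(1-\alpha)/20,\qquad
p(2-\alpha)\leq d-\kappa .
$$
Define
$$
q=d_1:=d-\kappa,\qquad \gamma=\alpha+\kappa,\qquad \mu=2-\gamma,\qquad
s=q/(1-\alpha).
$$
Then $\gamma<1$, $\mu>1$, $p\mu\leq q$, and $1/q+1/s\leq1/p$.

Take any $\varepsilon>\|\gb\|_{L_q(B_1)}$. We have to show that
$\phi\leq u+N\varepsilon$. The minimum principle gives
$u\geq\min_{\partial B_1}\phi\geq\phi-2$. We may therefore assume that
$\varepsilon\leq\varepsilon_0$, where
$\varepsilon_0(d,\delta)\in(0,1]$ is chosen below.

{\em Step 1. The potential.} Choose $n$ so that
$f:=|Lu|I_{B_1}I_{\gb>n}$ satisfies $\|f\|_{L_d}\leq\varepsilon$. Put
$\gb_1=\gb I_{B_1}I_{\gb\leq n}$. Then $Lu\leq\gb_1|Du|+f$. Introduce
$$
\nu=\varepsilon^{-q}\gb_1^q\,dx,\qquad
V(x)=\int|x-y|^\alpha\,\nu(dy),\qquad
m(x)=\sup_{r>0}r^{-\kappa}\nu(B_r(x)).
$$
The measure $\nu$ has bounded density and mass at most one. Hence
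$r^{-\kappa}\nu(B_r(x))$ is continuous in $(r,x)$ and tends to zero,
uniformly in $x$, as $r\to0$ or $r\to\infty$. So $m$ is continuous and the
supremum is attained. Also $V\in C^2$, $0\leq V\leq2$ in $\bar B_1$, and
$LV\geq0$, because
$$
\cP^-[\,|x|^\alpha]
=\alpha|x|^{\alpha-2}\big((d-1)\delta-(1-\alpha)\delta^{-1}\big)\geq0 .
$$
Since $s(1-\alpha)<d$, Minkowski's inequality gives, for any ball,
\begin{equation}\label{DV}
\|DV\|_{s,B_r(z)}\leq N\int(r+|y-z|)^{\alpha-1}\,\nu(dy).
\end{equation}

{\em Step 2. The corrector.} Put
$$
\gb_0=\gb_1I_{m<1/\varepsilon},\qquad
K=\gb_0(1+32\varepsilon|DV|)+f .
$$
Suppose that a ball $B_r(z)$ contains a point at which $m<1/\varepsilon$.
Then $\nu(B_\rho(z))\leq\varepsilon^{-1}(2\rho)^\kappa$ for all
$\rho\geq r$. Using this with $\rho=r$, and in \eqref{DV} with
$\rho=2^jr$, we find
$$
r\|\gb_0\|_{q,B_r(z)}\leq N\varepsilon^{1-1/q},\qquad
\varepsilon\|DV\|_{s,B_r(z)}\leq Nr^{\gamma-1}.
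$$
In every other ball $\gb_0=0$. H\"older's inequality now yields
$$
\|K\|_{E_{p,\mu}}\leq N\varepsilon^{1-1/q},\qquad
\|K\|_{L_p}\leq N\varepsilon .
$$
For the second bound we used $\|\gb_0\|_{L_q}\leq\varepsilon$ and
\eqref{DV} with $r=1$.

If $\varepsilon_0$ is small enough, Theorem \ref{thm-kr} applies to $\gb_0$
with $R_0=1$, and its part (ii) provides $w$ such that
$$
Lw+\gb_0|Dw|+K\leq0,\qquad |w|\leq N\varepsilon,\qquad
[w]_{C^\gamma(\bar B_1)}\leq1 .
$$

{\em Step 3. Comparison.} Consider
$$
\Phi=u-\phi-32\varepsilon V+w,\qquad
D=\{x\in B_1:\phi(x)>u(x),\ m(x)<1/\varepsilon\}.
$$
The set $D$ is open, and a.e.\ in $D$
$$
L\Phi\leq\gb_0|Du|+f-\gb_0|Dw|-K
\leq\gb_0\big(|Du|-|D\phi|-32\varepsilon|DV|-|Dw|\big)\leq\gb_0|D\Phi| .
$$
By Theorem \ref{thm-kr}\,(i), the minimum of $\Phi$ over $\bar B_1$ is
attained at a point $x_0\notin D$. Since
$|\Phi-(u-\phi)|\leq N\varepsilon$, it suffices to prove that
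\begin{equation}\label{goal}
u(x_0)\geq\phi(x_0)-3\varepsilon .
\end{equation}

We may assume that $u(x_0)<\phi(x_0)$. Then $x_0\in B_1$ and
$m(x_0)\geq1/\varepsilon$. Let $r$ be a radius at which $m(x_0)$ is
attained. Then $r^\kappa\leq\varepsilon$, and so $r\leq\varepsilon\leq1$.
By the minimum principle there is a point $y$ on the boundary of
$B_{3r}(x_0)\cap B_1$ with $u(y)\leq u(x_0)$. If $|y-x_0|=3r$, then Lemma
\ref{lem-well} gives
$$
\Phi(y)-\Phi(x_0)\leq3r-8r^\gamma+(3r)^\gamma<0,
$$
which is impossible. Hence $y\in\partial B_1$, and
$u(x_0)\geq u(y)\geq\phi(y)\geq\phi(x_0)-3r$. This proves \eqref{goal}.
\end{proof}

In the rest of this section one of the conditions (a)--(c) of Theorem
\ref{thm-harnack} holds with $R=1$. In case (b) we take $R_0=1$ and
$\theta=\theta(d,\delta,q/2)$ from Lemma \ref{lem-cz}. These conditions
persist when a smaller ball is dilated to $B_1$. In all cases $q>d-1$.
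Unless stated otherwise, constants depend only on $d,\delta,q$. We set
$\gb=0$ outside $B_1$.

\begin{lemma}\label{lem-comp}
Let {\rm(a)} or {\rm(b)} hold. For each $\eta\in(0,1)$ there is
$\varepsilon>0$ such that, if $u,\phi$ are as in Theorem \ref{thm-comp},
$0\leq u\leq1$, and $\|\gb\|_{L_q}\leq\varepsilon$, then $\phi\leq u+4\eta$.
\end{lemma}

\begin{proof}
Only case (b) is left. The function $v=(1-e^{-\eta u})/\eta$ is in
$W^2_d(B_1)$, satisfies $u-\eta\leq v\leq u$, and
$$
Lv\leq e^{-\eta u}\big(\gb|Du|-\eta\delta|Du|^2\big)
\leq\gb^2/(4\eta\delta).
$$
Take $h\geq0$ from Lemma \ref{lem-cz} with $f=(Lv)_+$ and $p=q/2>1$. Then
$\|h\|_{W^2_{q/2}}\leq N\varepsilon^2/\eta$. We have $L(v+h-\phi)\leq0$ in
$\{\phi>u\}$ and $v+h-\phi\geq-\eta$ on the boundary of this set. Hence
$\phi\leq u+h+\eta$ in $\bar B_1$.

Extend $h$ to $\bR^d$ by a Sobolev extension operator and fix $x_0\in B_1$.
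Since $q>d-1$, on a sphere $W^2_{q/2}$ embeds into $C$. By Fubini's theorem
there is $r\in(\eta,2\eta)$ such that $|h|\leq N(\eta)\varepsilon^2$ on
$\partial B_r(x_0)$. Recall that $h=0$ on $\partial B_1$. Take $y$ on the
boundary of $B_r(x_0)\cap B_1$ with $u(y)\leq u(x_0)$. Then
$$
\phi(x_0)\leq\phi(y)+2\eta\leq u(y)+h(y)+3\eta
\leq u(x_0)+N(\eta)\varepsilon^2+3\eta ,
$$
and it remains to take $\varepsilon$ small.
\end{proof}

\begin{lemma}\label{lem-compact}
Let $u_n$ be admissible solutions in $B_1$ corresponding to some
$a_n,\gb_n$, with $0\leq u_n\leq1$ and $\|\gb_n\|_{L_q}\to0$. Then a
subsequence converges uniformly in $\bar B_{3/4}$ to a function $u$ with
$\cP^-[u]\leq0\leq\cP^+[u]$ in $B_{3/4}$ in the viscosity sense.
\end{lemma}

\begin{proof}
{\em Cases} (a), (b). Let $v\in W^2_d(B_1)$ be admissible and
$0\leq v\leq1$. Replacing $v$ by $1-v$ if necessary, we may assume that
$\Gamma=\{v\geq1/2\}\cap B_{1/2}$ fills at least half of $B_{1/2}$. The
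function $\phi$ of Lemma \ref{lem-phi} does not exceed $1/2$, so $\Gamma$
does not meet $\{\phi>v\}$. By Lemma \ref{lem-comp}, $v\geq c_0/2$ in
$B_{1/2}$ if $\|\gb\|_{L_q}$ is small enough. After a dilation this gives,
for each $r\leq1/8$, all large $n$, and all $x\in\bar B_{3/4}$,
$$
\osc_{B_{r/2}(x)}u_n\leq(1-c_0/2)\osc_{B_r(x)}u_n .
$$
Since each $u_n$ is continuous, the sequence is equicontinuous in
$\bar B_{3/4}$. Passing to a subsequence, we have $u_n\to u$ uniformly.

Suppose that $\cP^-[u]\leq0$ fails. Then there are a point $x_0$ and a
quadratic polynomial $\phi$ with $\cP^-[\phi]>0$, $\phi(x_0)=u(x_0)$, and
$\phi<u$ in a punctured neighborhood of $x_0$. Take a small ball $B_r(x_0)$
in which $r|D\phi|\leq1$. For some $\eta>0$ and all large $n$ we have
$\phi+5\eta\leq u_n$ on its boundary. Lemma \ref{lem-comp} gives
$\phi(x_0)+\eta\leq u_n(x_0)$ for large $n$, a contradiction. The same
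argument for $1-u_n$ shows that $\cP^+[u]\geq0$.

{\em Case} (c). We use the complex variable $z$ and drop $n$ for the moment.
Put $\varepsilon=\|\gb\|_{L_q}$, $k=(1-\delta^2)/(1+\delta^2)$, and $f=u_z$.
Since
$$
Lu=2(a^{11}+a^{22})f_{\bar z}
+2\operatorname{Re}\big((a^{11}-a^{22}+2ia^{12})f_z\big),
$$
we have $f_{\bar z}=\mu f_z+Af$ in $B_1$, with measurable $\mu,A$ such that
$|\mu|\leq k$ and $|A|\leq\gb/\delta$. Set $\mu=A=0$ outside $B_1$.

Let $T$ be the Beurling transform. As $A$ is bounded, the Neumann series
gives a solution of $\psi-\mu T\psi=A$ in $L_s$ for some $s>2$, and $\psi=0$
outside $B_1$. By \cite{AIS} (see also \cite[Chapter 14]{AIM09}), for
$1+k<q\leq2$ the operator $I-\mu T$ is invertible in $L_q$, and the norm of
the inverse is bounded in terms of $k,q$. Note that $1+k=2/(1+\delta^2)$.
Let $\omega$ be the Cauchy transform of $\psi$ minus its mean over $B_2$.
Then $\omega$ is continuous and
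$$
\omega_{\bar z}-\mu\omega_z=A,\qquad
\|D\omega\|_{L_q(\bR^2)}+\|\omega\|_{L_q(B_2)}\leq N\varepsilon .
$$
The function $h=fe^{-\omega}\in W^1_{2,\loc}(B_1)$ satisfies
$|h_{\bar z}|\leq k|h_z|$, that is, it is quasiregular. We use two standard
facts \cite{AIM09}: such functions satisfy an interior H\"older estimate
depending only on $k$, and their class is closed under locally uniform
convergence. In particular, $u\in C^1$.

We claim that $|h|\leq N$ in $B_{5/6}$ if $\varepsilon$ is small. Take $t$
from Lemma \ref{lem-radius} for $F=|D\omega|^q$. Let $z_0\in B_t$ maximize
$(t-|z|)|h(z)|$, and put $r=(t-|z_0|)/2$. Then $|h|\leq2|h(z_0)|$ in
$B_r(z_0)$. Hence $|h-h(z_0)|\leq|h(z_0)|/4$ in $B:=B_{cr}(z_0)$, with
$c=c(k)\in(0,1)$. By the choice of $t$,
$$
\rho\|D\omega\|_{q,B_\rho(z_0)}\leq N\varepsilon\rho^{1-1/q},
\qquad cr\leq\rho\leq1 .
$$
Summing the Poincar\'e inequality over dyadic $\rho$, we get
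$\|\omega\|_{1,B}+r\|D\omega\|_{1,B}\leq N\varepsilon$. Let $\xi$ be a unit
complex number with $h(z_0)\xi=|h(z_0)|$. By Fubini's theorem, $B$ contains
a segment of length $cr$ and direction $\xi$ on which
$|\omega|\leq N\varepsilon$. For small $\varepsilon$ we have
$|f-h(z_0)|\leq|h(z_0)|/2$ on this segment. The derivative of $u$ along it
is then $2\operatorname{Re}(f\xi)\geq|h(z_0)|$. Thus $cr|h(z_0)|\leq1$,
which proves the claim.

Now restore $n$. Along a subsequence, $h_n$ converges locally uniformly in
$B_{5/6}$ to a quasiregular $h$. Fix a small $r$. For all large $n$ and each
$z\in\bar B_{3/4}$ there is a circle about $z$, of radius between $r$ and
$2r$, on which $|\omega_n|\leq1$. The oscillation of $u_n$ on that circle is
at most $Nr$, and by admissibility the same is true inside it. So a further
subsequence of $u_n$ converges uniformly in $\bar B_{3/4}$ to a Lipschitz
function $u$. We may also assume that $\omega_n\to0$ uniformly on almost
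every horizontal and vertical chord of $B_{3/4}$. Therefore $u_z=h$. Hence
$u\in W^2_{2,\loc}$ and $|u_{z\bar z}|\leq k|u_{zz}|$, which means that
$\cP^-[u]\leq0\leq\cP^+[u]$ a.e. By the Aleksandrov maximum principle these
inequalities hold in the viscosity sense too.
\end{proof}

\begin{lemma}\label{lem-small}
There is $\varepsilon_1>0$ such that, if $\beta_q(B_1)\leq\varepsilon_1$,
then every nonnegative admissible solution in $B_1$ satisfies
$\sup_{B_{1/4}}u\leq2N_0\inf_{B_{1/4}}u$.
\end{lemma}

\begin{proof}
There is $\varepsilon_2>0$ such that
\begin{equation}\label{rem}
\sup_{B_{2r/3}(x)}u\leq N_0\inf_{B_{2r/3}(x)}u
+\frac1{8N_0}\sup_{B_r(x)}u
\end{equation}
whenever $\bar B_r(x)\subset B_1$ and $\beta_q(B_r(x))\leq\varepsilon_2$.
Otherwise we could dilate a sequence of counterexamples to $B_1$ and divide
each by its supremum, and Lemma \ref{lem-compact} would contradict
\eqref{ks}.

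To remove the last term we need arbitrarily small balls in which $\beta_q$
stays small. Take $t$ from Lemma \ref{lem-radius} for $F=\gb^q$, and for
$j\geq0$ put
$$
t_j=t(1-2^{-j}),\qquad r_j=t_{j+2}-t_j=\tfrac32(t_{j+1}-t_j).
$$
If $|x|=t_j$, then $B_{r_j}(x)\subset\{y:||y|-t|<3r_j\}$, and so
$$
\int_{B_{r_j}(x)}\gb^q\,dy\leq N\varepsilon_1^qr_j
\leq N\varepsilon_1^qr_j^{d-q}.
$$
Here we used $d-q\leq1$. For small $\varepsilon_1$, \eqref{rem} thus holds
in all these balls.

Let $M_0=\inf_{B_{t_1}}u$ and $M_j=\sup_{B_{t_j}}u$ for $j\geq1$. Then
$$
M_{j+1}\leq N_0M_j+(8N_0)^{-1}M_{j+2},\qquad j\geq0 .
$$
The number $Q=\sup_{j\geq1}(2N_0)^{-j}M_j$ is finite, since $u$ is bounded
in $B_t$. It satisfies $Q\leq\frac12\max(M_0,Q)+\frac14Q$. Hence
$Q\leq M_0$, and in particular $M_1\leq2N_0M_0$. Finally, $t_1>1/4$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-harnack}]
We may assume that $R=1$ and, after adding a small constant, that $u>0$.
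Put $v=\log u$, $N_1=\log(2N_0)$, and $A=1+\beta_q(B_1)$. For
$x\in B_{3/4}$ define
$$
\rho(x)=\max\big\{r\leq1/16:\ \osc_{B_r(x)}v\leq N_1\big\}.
$$
This function is positive and Lipschitz with constant one. Let $\mathbb M$
be the Hardy--Littlewood maximal operator and $G=(\mathbb M(\gb^q))^{1/q}$.
Then $\beta_q(B_{4r}(x))\leq4rG(x)$, so Lemma \ref{lem-small} gives
$1/\rho\leq16+4G/\varepsilon_1$.

Let $s=(d-1+q)/2\in(d-1,q)$. By the weak type inequality,
$\|G\|_{L_s(B_1)}\leq N\|\gb\|_{L_q}$. Hence there is a sphere
$S=\partial B_t$, $t\in(1/2,3/4)$, with $\|1/\rho\|_{L_s(S)}\leq NA$. Fix
$x_0\in S$. For $x\in S$ let $\psi(x)$ be the infimum of $\int\rho^{-1}\,dl$
over rectifiable curves in $S$ joining $x_0$ to $x$. Then $\psi$ is
Lipschitz on $S$, and its tangential gradient is at most $1/\rho$. Since
$s>d-1$, the embedding theorem on $S$ gives $\psi\leq NA$.

Cut such a curve into consecutive arcs, where the arc starting at $y$ has
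length $\rho(y)/2$, except that the last arc may be shorter. Along each arc
$v$ changes by at most $N_1$. On the arc starting at $y$ we have
$\rho\leq3\rho(y)/2$, so each full arc contributes at least $1/3$ to the
integral. Therefore $|v(x)-v(x_0)|\leq N_1(1+3\psi(x))$. By admissibility,
$$
\osc_{B_{1/2}}v\leq\osc_Sv\leq NA ,
$$
which is \eqref{harnack}.
\end{proof}

\section{Existence and uniqueness}\label{sec-dir}

Here $\Omega$ and $a$ are as in Theorem \ref{thm-dir}. Fix $M<\infty$ and
let $\cB$ be the set of bounded vector fields $b$ which vanish outside
$\Omega$ and satisfy $\|b\|_{L_{d,\infty}}\leq M$. For $b\in\cB$, $q<d$,
and every ball,
$$
r\|b\|_{q,B_r(x)}\leq N(d,q)M .
$$
So Theorem \ref{thm-harnack}\,(a) and Corollary \ref{cor} apply in all
balls, uniformly over $\cB$ and for any ellipticity constant.

In the two lemmas below $g$ is smooth and $|g|\leq1$. The constants $N$ and
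$\sigma\in(0,1)$ depend only on $d,\delta,M,\Omega,g$, and $\sigma$ may
decrease from line to line.

\begin{lemma}\label{lem-bdry}
For $b\in\cB$, $x_0\in\partial\Omega$, and $x\in\Omega$ we have
$|u[b](x)-g(x_0)|\leq N|x-x_0|^\sigma$.
\end{lemma}

\begin{proof}
For small $\rho$ write $g-g(x_0)=g_1+g_2$ with smooth $g_i$, where
$|g_1|\leq N\rho$, $|g_2|\leq2$, and $g_2=0$ in $B_\rho(x_0)$. Let $u_1,u_2$
be the corresponding solutions. Then $|u_1|\leq N\rho$. Flatten the boundary
near $x_0$ by a $C^2$ map and extend $u_2$ by odd reflection. In a ball of
radius $\rho/N$ we obtain a $W^2_d$-solution of an equation of type
\eqref{eq}. Its main coefficients are measurable and uniformly elliptic, and
its drift is bounded, with $L_{d,\infty}$-norm at most $N$. By Corollary
\ref{cor}, $|u_2(x)|\leq N(|x-x_0|/\rho)^\sigma$. Now take
$\rho=|x-x_0|^{1/2}$.
\end{proof}

\begin{lemma}\label{lem-ball}
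If $b,b'\in\cB$ coincide outside a ball of radius $r$, then
$|u[b]-u[b']|\leq Nr^\sigma$ in $\Omega$.
\end{lemma}

\begin{proof}
We may assume that $r$ is small and that the ball is $B_r$. Put $u=u[b]$ and
$w=u-u[b']$. Then $w$ solves \eqref{eq} in $\Omega\setminus\bar B_r$ and
vanishes on $\partial\Omega$. If $\bar B_{\sqrt r}\not\subset\Omega$, the
result follows from Lemma \ref{lem-bdry} and the maximum principle.

Let $\bar B_{\sqrt r}\subset\Omega$. Let $h$ solve \eqref{eq} in
$\Omega\setminus\bar B_r$ with $h=0$ on $\partial B_r$ and $h=1$ on
$\partial\Omega$. This function is positive inside, and it is the same for
$b$ and $b'$. Put $H=\max_{\partial B_{2r}}h$, $c=\max_{\bar B_r}u$, and
$$
A(\rho)=\max_{\partial B_\rho}\frac{u-c}{h},\qquad
2r\leq\rho\leq\sqrt r .
$$
The maximum principle gives $0\leq A(\rho)\leq2$.

Let $2r\leq\rho\leq\sqrt r/2$. The function $v=A(2\rho)h-(u-c)$ is a
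nonnegative solution in $B_{2\rho}\setminus\bar B_r$. By the minimum
principle for $u$, at some point of $\partial B_\rho$ we have $u\leq c$, and
so $v\geq A(2\rho)h$. Apply Theorem \ref{thm-harnack} to $v$ and to $h$
along a chain of balls covering $\partial B_\rho$. This gives
$v\geq N^{-1}A(2\rho)h$ on all of $\partial B_\rho$, that is,
$A(\rho)\leq(1-N^{-1})A(2\rho)$. By iteration, $A(2r)\leq Nr^\sigma$.

Applying this to $-u$ as well, we obtain
$$
\osc_{B_{2r}}u\leq\osc_{B_r}u+Nr^\sigma H .
$$
The first inequality in \eqref{holder} now yields
$\osc_{B_{2r}}u\leq Nr^\sigma H$. The same holds for $u[b']$, and hence for
$w$.

Suppose that $W=\max_{\bar\Omega}w>0$. This maximum is attained in
$\bar B_r$, and $w\leq W(1-h)$ outside $B_r$. At a point of
$\partial B_{2r}$ where $h=H$ we get
$$
WH\leq W-w\leq\osc_{B_{2r}}w\leq Nr^\sigma H .
$$
Thus $W\leq Nr^\sigma$. The lower bound follows by exchanging $b$ and $b'$.
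\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-dir}]
Sequences $b_n$ as in the statement exist, for instance
$b_n=bI_{|b|\leq n}$. Each of them lies in some $\cB$ and converges to $b$
in $L_t(\Omega)$ for all $t<d$.

{\em Step 1. Convergence.} Two such sequences can be interlaced, so it
suffices to show that $u[b_n]$ is a Cauchy sequence in $C(\bar\Omega)$. By
the maximum principle we may assume that $g$ is smooth and $|g|\leq1$.

Take $\sigma$ from the two lemmas. Choose $d_0<p<q<d$ with
$d-q\leq\sigma/2$, put $\mu=q/p$, and take $\hat b,\theta$ from Theorem
\ref{thm-kr}. Let $R_0\leq1/2$ be so small that Assumption \ref{bmo} holds.
Given $n,m$, put $\gb=|b_n|+|b_m|$. Let $U$ be the open set of points $x$
such that
\begin{equation}\label{bad}
\beta_q(B_r(x))>2^{-d}\hat b
\end{equation}
for some $r\leq2R_0$. Then $\gb I_{U^c}$ satisfies \eqref{morrey}, because a
ball of radius $r$ containing a point $x\notin U$ lies in $B_{2r}(x)$.

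By Vitali's lemma there are disjoint balls $B_{r_i}(x_i)$, $r_i\leq2R_0$,
satisfying \eqref{bad} and such that the balls $B_{5r_i}(x_i)$ cover $U$.
They are finite in number, since $\gb$ is bounded and has bounded support.
Moreover,
$$
\sum_ir_i^\sigma\leq(2R_0)^{\sigma/2}\sum_ir_i^{d-q}
\leq NR_0^{\sigma/2}\|\gb\|^q_{L_q}\leq NR_0^{\sigma/2}.
$$
Put $v=u[b_nI_{U^c}]$ and $v'=u[b_mI_{U^c}]$. We remove the drift from the
sets $U\cap B_{5r_i}(x_i)$ one at a time. All intermediate drifts are in
$\cB$, so Lemma \ref{lem-ball} gives
\begin{equation}\label{cut}
|u[b_n]-v|+|u[b_m]-v'|\leq NR_0^{\sigma/2},
\end{equation}
with $N$ independent of $n,m,R_0$.

Let $D=\{x\in\Omega:\dist(x,\partial\Omega)>R_0\}$, and let $N'$ denote
constants which may depend on $R_0$ but not on $n,m$. Outside $D$ we have
$|v-v'|\leq NR_0^\sigma$ by Lemma \ref{lem-bdry}. By Theorem
\ref{thm-kr}\,(iii), $\|Dv'\|_{L_s(D)}\leq N'$ for $1/s=1/p-1/d$. Since
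$p>d_0$, there is $t<d$ with $1/s+1/t\leq1/d_0$. Also
$$
L(v-v')+I_{U^c}b_n^iD_i(v-v')=I_{U^c}(b_m^i-b_n^i)D_iv' .
$$
Theorem \ref{thm-kr}\,(i) and \eqref{cut} therefore yield
$$
|u[b_n]-u[b_m]|\leq NR_0^{\sigma/2}+N'\|b_n-b_m\|_{L_t(\Omega)} .
$$
Let $n,m\to\infty$ and then $R_0\to0$. This shows that $u_n:=u[b_n]$
converges uniformly to some $u$. The boundary condition and \eqref{harnack}
pass to the limit.

{\em Step 2. The equation.} Here $g$ is merely continuous. By Corollary
\ref{cor}, $u_n$ is bounded in $C^\sigma_{\loc}(\Omega)$ for some
$\sigma\in(0,1)$. As in \cite{RZ}, we combine this with Nirenberg's
inequality \cite{Ni}. Take $p\in(d/2,d/(2-\sigma))$ and put
$$
t=p(2-\sigma)<d,\qquad s=t/(1-\sigma),
$$
so that $1/p=1/t+1/s$. In a ball the inequality reads
$$
\|Dv\|_{L_s}\leq N\|D^2v\|_{L_p}^{p/s}\|v\|_{C^\sigma}^{1-p/s}
+N\|v\|_{C^\sigma}.
$$
Fix a ball $\bar B_{2R}(x)\subset\Omega$ and put
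$J_n(r)=\|D^2u_n\|_{L_p(B_r(x))}$. We have
$\|Lu_n\|_{L_p}\leq\|b_n\|_{L_t}\|Du_n\|_{L_s}$ in any ball. The interior
$W^2_p$-estimate for $L$ with $a\in VMO$ (see \cite{CFL,Kr08}) and Young's
inequality give, for $R\leq r<\rho\leq2R$,
$$
J_n(r)\leq NJ_n(\rho)^{p/s}+N(\rho-r)^{-2}
\leq\tfrac18J_n(\rho)+N(\rho-r)^{-2},
$$
with $N$ independent of $n$. Iterating along the radii $R(2-2^{-j})$ we get
$J_n(R)\leq N$. Hence, locally, $D^2u_n\to D^2u$ weakly in $L_p$ and
$Du_n\to Du$ weakly in $L_s$. Since $b_n\to b$ in $L_t$, the function $u$
satisfies \eqref{eq} a.e.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} D. Albritton and H. Dong, {\em Regularity properties of passive
scalars with rough divergence-free drifts}, Arch. Ration. Mech. Anal.
247 (2023).

\bibitem{AIM06} K. Astala, T. Iwaniec, and G. Martin, {\em Pucci's
conjecture and the Alexandrov inequality for elliptic PDEs in the plane},
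J. Reine Angew. Math. 591 (2006).

\bibitem{AIM09} K. Astala, T. Iwaniec, and G. Martin, Elliptic partial
differential equations and quasiconformal mappings in the plane, Princeton
University Press, 2009.

\bibitem{AIS} K. Astala, T. Iwaniec, and E. Saksman, {\em Beltrami operators
in the plane}, Duke Math. J. 107 (2001).

\bibitem{BS} P. Bella and M. Sch\"affner, {\em Local boundedness and Harnack
inequality for solutions of linear nonuniformly elliptic equations},
Comm. Pure Appl. Math. 74 (2021).

\bibitem{BN} L. Bers and L. Nirenberg, {\em On a representation theorem for
linear elliptic systems with discontinuous coefficients and its
applications}, Convegno Internazionale sulle Equazioni Lineari alle Derivate
Parziali (Trieste, 1954), Cremonese, Rome, 1955.

\bibitem{CC} L.A. Caffarelli and X. Cabr\'e, Fully nonlinear elliptic
equations, Amer. Math. Soc., 1995.

\bibitem{CEF} M.C. Cerutti, L. Escauriaza, and E.B. Fabes, {\em Uniqueness
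in the Dirichlet problem for some elliptic operators with discontinuous
coefficients}, Ann. Mat. Pura Appl. 163 (1993).

\bibitem{CTW} S. Chen, N.S. Trudinger, and X.-J. Wang, {\em Sharp maximum
estimates for linear uniformly elliptic equations with measurable
coefficients}, arXiv:2610.23596.

\bibitem{CFL} F. Chiarenza, M. Frasca, and P. Longo,
{\em $W^{2,p}$-solvability of the Dirichlet problem for nondivergence
elliptic equations with VMO coefficients}, Trans. Amer. Math. Soc.
336 (1993).

\bibitem{DKi} H. Dong and D. Kim, {\em On the $L_p$-solvability of higher
order parabolic and elliptic systems with BMO coefficients}, Arch. Ration.
Mech. Anal. 199 (2011).

\bibitem{DKr} H. Dong and N.V. Krylov, {\em Aleksandrov's estimates for
elliptic equations with drift in a Morrey spaces containing $L_d$},
Proc. Amer. Math. Soc. 150 (2022).

\bibitem{Ev} L.C. Evans, {\em Some estimates for nondivergence structure,
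second order elliptic equations}, Trans. Amer. Math. Soc. 287 (1985).

\bibitem{GT} D. Gilbarg and N.S. Trudinger, Elliptic partial differential
equations of second order, Springer, 2001.

\bibitem{Kr08} N.V. Krylov, Lectures on elliptic and parabolic equations in
Sobolev spaces, Amer. Math. Soc., 2008.

\bibitem{Kr21} N.V. Krylov, {\em Linear and fully nonlinear elliptic
equations with Morrey drift}, arXiv, August 2021.

\bibitem{Kr26} N.V. Krylov, Stochastic It\^o equations and parabolic
second-order equations with singular drift, arXiv:2605.03236.

\bibitem{KS} N.V. Krylov and M.V. Safonov, {\em A certain property of
solutions of parabolic equations with measurable coefficients}, Izv. Akad.
Nauk SSSR Ser. Mat. 44 (1980).

\bibitem{La} E.M. Landis, Second order equations of elliptic and parabolic
type, Amer. Math. Soc., 1998.

\bibitem{Ma} J.J. Manfredi, {\em Weakly monotone functions}, J. Geom. Anal.
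4 (1994).

\bibitem{Mo} C. Mooney, {\em Harnack inequality for degenerate and singular
elliptic equations with unbounded drift}, J. Differential Equations
258 (2015).

\bibitem{NU} A.I. Nazarov and N.N. Ural'tseva, {\em The Harnack inequality
and related properties for solutions of elliptic and parabolic equations
with divergence-free lower-order coefficients}, St. Petersburg Math. J.
23 (2012).

\bibitem{Ni} L. Nirenberg, {\em An extended interpolation inequality},
Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem{RZ} M. R\"ockner and G. Zhao, {\em SDEs with critical time
dependent drifts: weak solutions}, arXiv:2012.04161.

\bibitem{Sa94} M.V. Safonov, {\em On a weak uniqueness for some elliptic
equations}, Comm. Partial Differential Equations 19 (1994).

\bibitem{Sa10} M.V. Safonov, {\em Non-divergence elliptic equations of
second order with unbounded drift}, Amer. Math. Soc. Transl. Ser. 2,
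229 (2010).

\bibitem{SS} B. Sirakov and P. Souplet, {\em The V\'azquez maximum principle
and the Landis conjecture for elliptic PDE with unbounded coefficients},
Adv. Math. 387 (2021).

\bibitem{Wi} N. Winter, {\em $W^{2,p}$ and $W^{1,p}$-estimates at the
boundary for solutions of fully nonlinear, uniformly elliptic equations},
Z. Anal. Anwend. 28 (2009).

\end{thebibliography}

\end{document}
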